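\documentclass[11pt]{article}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist{nosep}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\F{\mathbb{F}}
\newcommand\mcx{\mathcal{X}}
\newcommand\mcz{\mathcal{Z}}
\newcommand\mcc{\mathcal{C}}
\newcommand\mcf{\mathcal{F}}
\newcommand\dd{\,\mathrm{d}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Poly}{Poly}
\let\phi\varphi
\let\epsilon\varepsilon

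\title{An Ergodic Correspondence Principle for Cyclic Groups\\ via Local Rigidity of Structured Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Nilmanifolds govern both the multiple ergodic averages of a measure-preserving system and their finite counterparts on a cyclic group,
\[
\frac1N\sum_{n=1}^N T^nf_1\cdots T^{sn}f_s
\qquad\text{and}\qquad
\E_{v\in\Z/p\Z} f_1(x+v)\cdots f_s(x+sv).
\]
In each case the average is controlled by a uniformity seminorm, and a deep theorem describes the functions for which this seminorm is large. On the ergodic side, let $Z_s$ be the factor characterized by $\E(f\mid Z_s)=0\Leftrightarrow\|f\|_{U^{s+1}(X)}=0$.

\begin{theorem*}[Host--Kra structure theorem \cite{HK05}]
For every ergodic $\Z$-system and every $s\ge1$, the factor $Z_s$ is an inverse limit of $s$-step nilsystems.
\end{theorem*}

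On the finite side, the inverse theorem of Green, Tao, and Ziegler \cite{GTZ} says that a bounded function with large Gowers $U^{s+1}$-norm correlates with a nilsequence of degree $s$ and bounded complexity. Tao \cite{Tao} outlined a route from the finite theorem to the ergodic one. Van Den Eeckhaut and Jamneshan \cite{VJ,VdE} completed it, using a local rigidity property of self-joinings of nilsystems.

To our knowledge, there has been no route back. Furstenberg's correspondence principle only records bounded shifts, so it loses the Gowers norms, and the system it produces need not be ergodic. Tao and Ziegler \cite{TZ10}, and later Jamneshan and Tao \cite{JT}, repair both defects by using infinitely many random shifts. The acting group is then infinitely generated, and the Host--Kra theorem does not apply to it.

The main result of this paper is that \emph{one} random shift is enough. Let $\F$ be an ultraproduct of fields $\Z/p_j\Z$ with $p_j\to\infty$, and equip its powers with Loeb measure. Let $\mcf$ be a countable family of bounded measurable functions on $\F^d$. For $h\in\F$, let $X_h$ be the $\Z^d$-system given by the shifts $x\mapsto x+ha$, $a\in\Z^d$, acting on the $\sigma$-algebra $\mcx_h$ generated by the corresponding shifts of $\mcf$. We write $\mu_h^{[k]}$ for its Host--Kra cube measures, and $[M]:=\{1,\dots,M\}$.

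\begin{maintheorem}[Correspondence principle]\label{thm:A}
Let $d\ge1$. For almost every $h\in\F$ the following hold.
\begin{enumerate}[(i)]
\item Every finite index subgroup of $\Z^d$ acts ergodically on $X_h$.
\item For all $k\ge1$ and $\phi_\omega\in L^\infty(\mcx_h)$,
\[
\int\bigotimes_{\omega\in\{0,1\}^k}\phi_\omega\dd\mu_h^{[k]}
=\int_{(\F^d)^{k+1}}\prod_{\omega\in\{0,1\}^k}\phi_\omega(x+\omega\cdot v)\dd(x,v).
\]
In particular, the Gowers--Host--Kra seminorms of $X_h$ are the Gowers norms.
\item If $d=1$, then for all $L_1,\dots,L_n\in\Z^r$ and $\phi_i\in L^\infty(\mcx_h)$,
\[
\lim_{M_r\to\infty}\E_{a_r\in[M_r]}\cdots\lim_{M_1\to\infty}\E_{a_1\in[M_1]}\int_\F\prod_{i}\phi_i(x+hL_i\cdot a)\dd x
=\int_{\F^{r+1}}\prod_{i}\phi_i(x+L_i\cdot v)\dd(x,v).
\]
\end{enumerate}
\end{maintheorem}

Parts (i) and (ii) are proved without any inverse theorem and without nilmanifolds. Ergodic averages have no universal rate of convergence, but part (i) amounts to such a rate along most dilates.

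\begin{maintheorem}[Uniform ergodic theorem]\label{thm:B}
Let $P\subseteq\Z^d$ be finite and let $\epsilon>0$. There exists $M_0$ such that for all $M\ge M_0$, all primes $p\ge M_0$, and all $1$-bounded functions $f_m$ on $(\Z/p\Z)^d$,
\[
\E_{h\in\Z/p\Z}\ \E_{x\in(\Z/p\Z)^d}
\Big|\E_{a\in[M]^d}\prod_{m\in P}f_m(x+ha+hm)-\E_{y\in(\Z/p\Z)^d}\prod_{m\in P}f_m(y+hm)\Big|^2\le\epsilon .
\]
\end{maintheorem}

Thus a random grid of bounded size sees the pattern $hP$ with the same frequency as the whole group does. This is not a formal consequence of the randomness of $h$, and it fails if $\Z/p\Z$ is replaced by $(\Z/p\Z)^2$. Indeed, take $d=2$ and $f(x_1,x_2)=\exp(2\pi i\det(x_1,x_2)/p)$. Then $f(x_1+h,x_2)\overline{f(x_1,x_2)}$ has mean zero for $h\neq0$, yet it is invariant under all shifts by $ha$.

Both theorems rest on a finite analogue of the local rigidity in \cite{VJ,VdE}: approximate symmetries of a structured function cannot add up.

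\begin{maintheorem}[Local rigidity of structured functions]\label{thm:C}
Let $k\ge1$ and $\epsilon>0$. There exists $\delta>0$ with the following property. Let $V$ be a finite abelian group whose order has no prime factor below $1/\delta$, and let $b\colon V\to\C$ be $1$-bounded with $|\E b\overline f|\le\|f\|_{U^{k+1}(V)}$ for all $f$. If $u$ is an automorphism of $V$ with $\|b\circ u-b\|_2\le\delta$, then $\|b\circ u^t-b\|_2\le\epsilon$ for all $t\in\Z$.
\end{maintheorem}

We give two applications. The first is the missing converse to \cite{Tao,VJ,VdE}: the Host--Kra theorem for a single totally ergodic transformation implies the Green--Tao--Ziegler theorem. It even implies a stronger statement, in which the nilsequence can be computed from the values of $f$ on one short progression. Nilsequences and their complexity are understood as in \cite[Appendix A]{VdE}.

\begin{maintheorem}[Inverse theorem along one progression]\label{thm:D}
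Let $s\ge1$, let $\delta>0$, and let $\epsilon\colon\N\to(0,1)$ be any function. There exists $M$ with the following property. Let $p\ge M$ be prime, and let $f\colon\Z/p\Z\to\C$ be $1$-bounded with $\|f\|_{U^{s+1}}\ge\delta$. Then for all but at most $\delta p$ values of $h$, there are $R\le M$, a $p$-periodic nilsequence $\psi$ of degree $s$ and complexity $R$, and a polynomial $Q$ in the variables $z_m,\overline{z_m}$, $|m|\le M$, with degree and coefficients bounded by $M$, such that
\[
\big|\E_xf(x)\overline{\psi(x)}\big|\ge 1/R
\qquad\text{and}\qquad
\E_x\big|\psi(x)-Q\big((f(x+mh))_{|m|\le M}\big)\big|^2\le\epsilon(R).
\]
\end{maintheorem}

The first inequality alone is known, and with good bounds \cite{Man14,Man18,LSS}, whereas our argument gives no bounds. The new points are the second inequality and the source of the theorem. Its formulation is modeled on the strong inverse conjecture of Jamneshan, Shalom, and Tao \cite{JST}, which allows many independent shifts and which they disprove over $\F_2^n$.

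The second application says that one-dimensional statistics determine all others. For $A\subseteq\Z/p\Z$ and finite $\Sigma\subseteq\Z^r$, let $t(\Sigma,A)$ be the proportion of $(x,v)\in(\Z/p\Z)^{1+r}$ such that $x+L\cdot v\in A$ for all $L\in\Sigma$.

\begin{maintheorem}[Progressions determine linear configurations]\label{thm:E}
Let $\Sigma\subseteq\Z^r$ be finite and let $\epsilon>0$. There exists $M$ such that for all primes $p,p'\ge M$ and all $A\subseteq\Z/p\Z$, $A'\subseteq\Z/p'\Z$, if $|t(S,A)-t(S,A')|\le1/M$ for every $S\subseteq[M]$, then $|t(\Sigma,A)-t(\Sigma,A')|\le\epsilon$.
\end{maintheorem}

Let us indicate the proof of Theorem \ref{thm:A}(i). We treat $h$ as a further variable. The shift by $ha$ then becomes a linear automorphism $(x,h)\mapsto(x+ha,h)$ of $\F^{d+1}$. A failure of ergodicity yields a function which is invariant under these automorphisms and depends on $x$. The concatenation theorem of Tao and Ziegler \cite{TZ16} shows that this function is structured. By local rigidity, it is then invariant under all nonstandard powers of the automorphisms. Since $\F$ is an ultraproduct of cyclic groups, these powers move $x$ to any other point, which is a contradiction.

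Several earlier works are close to ours. Higher order Fourier analysis on ultraproducts, including the decomposition into rank one modules that we use, is due to Szegedy \cite{Sz}. Candela and Szegedy \cite{CS1,CS2} derive the ergodic and the finite theorem from a common structure theorem for cubic couplings, but not one from the other. For $d=1$, the average over $h$ of the systems $X_h$ is strongly stationary, and Frantzikinakis \cite{Fr} described the ergodic components of such systems. Theorem \ref{thm:A} says that for our systems these components are the $X_h$ themselves. For $d=1$ we expect that this could also be extracted from the inverse theorem and equidistribution theory, but such a proof could not be used to deduce the inverse theorem.

The paper is organized as follows. Section \ref{sec:prelim} collects background on ultraproducts and cubes. Section \ref{sec:rigidity} proves local rigidity. Section \ref{sec:corr} proves Theorem \ref{thm:A}(i), (ii) and Theorem \ref{thm:B}. Section \ref{sec:inverse} recovers the inverse theorem, and Section \ref{sec:linear} proves Theorem \ref{thm:A}(iii) and Theorem \ref{thm:E}.

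\section{Preliminaries on ultraproducts and cubes}\label{sec:prelim}

\subsection{Hyperfinite groups}

We write $\lim_j$ for the limit along a fixed non-principal ultrafilter on $\N$. A \emph{hyperfinite group} $V$ is an ultraproduct of finite abelian groups $V_j$. Subsets, maps, and integers given by sequences indexed by $j$ are called \emph{internal}. In particular, an internal automorphism $u=(u_j)$ has a power $u^t=(u_j^{t_j})$ for every internal integer $t=(t_j)$.

We equip $V$ with its Loeb probability measure and use the following standard facts; see \cite{Sz,JT}. A bounded measurable function agrees almost everywhere with $\lim_jf_j$ for uniformly bounded $f_j\colon V_j\to\C$, and its integral is $\lim_j\E f_j$. We always work with such representatives. Internal surjective homomorphisms preserve the measure. Fubini's theorem holds for functions that are measurable for the Loeb measure of a product $V\times V'$.

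We call $V$ \emph{divisible} if the least prime factor of $|V_j|$ tends to infinity. Then $V$ is a vector space over $\Q$, and an integer matrix with linearly independent rows defines a surjective homomorphism $V^n\to V^m$.

\subsection{Structured functions}

Let $\mcc$ denote complex conjugation. For $f\in L^\infty(V)$ and $(x,v)\in V\times V^k$, put
\[
\Delta^kf(x,v):=\prod_{\omega\in\{0,1\}^k}\mcc^{|\omega|}f(x+\omega\cdot v),
\qquad \|f\|_{U^k}^{2^k}:=\int\Delta^kf .
\]
There are $\sigma$-algebras $\mcz_k(V)$, $k\ge0$, with $\mcz_0(V)$ trivial, such that
\[
\E(f\mid\mcz_k(V))=0\quad\Longleftrightarrow\quad\|f\|_{U^{k+1}}=0 .
\]
The space $L^2(\mcz_k(V))$ is the closed span of the dual functions $x\mapsto\int_{V^{k+1}}\prod_{\omega\ne0}f_\omega(x+\omega\cdot v)\dd v$. These are elementary consequences of the Cauchy--Schwarz inequality; see \cite{Sz}. A bounded $\mcz_k(V)$-measurable function is said to be \emph{of order $k$}.

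If $L\colon V'\to V$ is an internal surjective homomorphism, then composition with $L$ preserves the Gowers norms and sends dual functions to dual functions. Hence it commutes with the conditional expectations onto $\mcz_k$, and
\begin{equation}\label{eq:pullback}
f\text{ is of order }k\quad\Longleftrightarrow\quad f\circ L\text{ is of order }k .
\end{equation}

\subsection{Separable models}

For an ergodic action of a countable abelian group on $(X,\mu)$, one sets $\mu^{[0]}:=\mu$ and lets $\mu^{[k+1]}$ be the relatively independent square of $\mu^{[k]}$ over the invariant $\sigma$-algebra of the diagonal action. These measures define the seminorms and the factors $Z_k$. We need one basic fact about them, which precedes the structure theory proper. It is proved in \cite[Section 6]{HK05} for $\Z$, and in \cite[Sections 3 and 4]{BTZ} in general.

\begin{proposition}\label{prop:abelian}
For $k\ge1$, the factor $Z_k$ is an extension of $Z_{k-1}$ by a compact abelian group. Its cocycle $\rho$ is of type $k$, meaning that $\sum_{\omega\in\{0,1\}^k}(-1)^{|\omega|}\rho(z_\omega)$ is a coboundary for the diagonal action on the cube measure $\mu^{[k]}$ of $Z_{k-1}$.
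\end{proposition}

The next lemma, a variant of \cite[Proposition 5.1]{JT}, makes this available on $V$.

\begin{lemma}\label{lem:model}
Let $u$ be an internal automorphism of $V$ and let $b\in L^\infty(V)$. There are a countable subgroup $\Lambda=u\Lambda$ of $V$ and a countably generated $\sigma$-algebra $\mcx$, invariant under $u$ and under the shifts by $\Lambda$, such that $b$ is $\mcx$-measurable and the following hold. The $\Lambda$-system on $\mcx$ is ergodic, its measure $\mu^{[k]}$ is the law of $(x+\omega\cdot v)_\omega$, and its factor $Z_k$ is $\mcx\cap\mcz_k(V)$.
\end{lemma}

\begin{proof}
For $F\in L^\infty(V\times V^k)$, let $F^*(x,v):=\int F(y,v)\dd y$. Expanding the square gives
\[
\int_{V^n}\Big\|\frac1n\sum_{i=1}^nF(\cdot+a_i,\cdot)-F^*\Big\|_2^2\dd a\le\frac{\|F\|_2^2}{n}.
\]
So there is a countable set $\Lambda_F\subseteq V$ such that $F^*$ lies in the closed convex hull of the corresponding shifts of $F$. For every subgroup $\Lambda\supseteq\Lambda_F$, the function $F^*$ is then the orthogonal projection of $F$ onto the $\Lambda$-invariant functions.

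By enlarging them alternately, we find a countable subgroup $\Lambda$ and a countable $*$-algebra $\mathcal A\ni b$ over $\Q(i)$ with the following properties. Both are stable under $u^{\pm1}$. The algebra is stable under shifts by $\Lambda$ and under each $\E(\cdot\mid\mcz_k(V))$. Finally, $\Lambda_F\subseteq\Lambda$ whenever $F=\prod_\omega f_\omega(x+\omega\cdot v)$ with $f_\omega\in\mathcal A$. Let $\mcx$ be generated by $\mathcal A$.

The case $k=0$ gives ergodicity. If the claim on $\mu^{[k]}$ holds, then $\int F\otimes F'\dd\mu^{[k+1]}=\int F^*F'^*$, which is the claim on $\mu^{[k+1]}$. In particular, the seminorms of the system are the Gowers norms. For $f\in L^\infty(\mcx)$, the function $\E(f\mid\mcz_k(V))$ is $\mcx$-measurable and orthogonal to all bounded functions of zero $U^{k+1}$-norm, and it differs from $f$ by such a function. Hence it equals $\E(f\mid Z_k)$.
\end{proof}

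\begin{definition}
A \emph{character of order $k\ge1$} on $V$ is a measurable function $\chi$ of modulus one such that $\Delta^{k+1}\chi$ is of order $k-1$ on $V^{k+2}$.
\end{definition}

By \eqref{eq:pullback}, this property is preserved by pulling back along internal surjective homomorphisms, and by multiplying with functions of order $k-1$ and modulus one.

\begin{lemma}\label{lem:decomposition}
Let $k\ge1$, and let $b$ be of order $k$ with $b\circ u=b$. Then $b$ is an $L^2$-convergent sum of $u$-invariant functions, each of which is a finite sum of functions $c\chi$. Here $c$ is of order $k-1$, $\chi$ is a character of order $k$, and $c\chi$ is invariant under $u^r$ for some $r\in\N$.
\end{lemma}

\begin{proof}
Work in the system of Lemma \ref{lem:model}, and let $K$ be the group from Proposition \ref{prop:abelian}. For $\xi\in\widehat K$, let $\chi_\xi$ be the composition of $\xi$ with the $K$-coordinate. Then
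\[
L^2(Z_k)=\bigoplus_\xi\mathcal M_\xi,\qquad\mathcal M_\xi:=\chi_\xi L^2(Z_{k-1}).
\]
As the cocycle is of type $k$, the function $\bigotimes_{\omega\in\{0,1\}^k}\mcc^{|\omega|}\chi_\xi$ is the product of an invariant function and a function of the $Z_{k-1}$-coordinates, both of modulus one. Under $\mu^{[k+1]}$, an invariant function takes the same value on the two halves of the cube. Hence $\Delta^{k+1}\chi_\xi$ depends only on the $Z_{k-1}$-coordinates of the vertices, and $\chi_\xi$ is a character of order $k$.

We claim that $u$ permutes the spaces $\mathcal M_\xi$. Since $u\Lambda=\Lambda$, each shift by $\Lambda$ multiplies $\chi:=\chi_\xi\circ u$ by a $Z_{k-1}$-measurable function. Choose $\zeta$ with $c:=\E(\chi\overline{\chi_\zeta}\mid Z_{k-1})\ne0$. Then $|c|$ is invariant, hence a non-zero constant, and $\chi\overline{\chi_\zeta}/c$ is invariant, hence constant. Thus $\mathcal M_\xi\circ u=\mathcal M_\zeta$.

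It follows that $u$ permutes the components $\chi_\xi\E(b\overline{\chi_\xi}\mid Z_{k-1})$ of $b$. These are orthogonal and $u$ preserves norms, so the non-zero ones have finite orbits. Grouping them by orbits gives the decomposition.
\end{proof}

\section{Local rigidity of structured functions}\label{sec:rigidity}

The goal of this section is the following form of Theorem \ref{thm:C}.

\begin{theorem}\label{thm:rigidity}
Let $V$ be a divisible hyperfinite group, let $u$ be an internal automorphism of $V$, and let $b$ be of order $k\ge0$. If $b\circ u=b$ almost everywhere, then $b\circ u^t=b$ almost everywhere for every internal integer $t$.
\end{theorem}

\subsection{Proof strategy}

We argue by induction on $k$. Suppose first that $b$ is a character. The induction hypothesis applies to $\Delta^{k+1}b$, and shows that $(b\circ u^t)/b$ is a polynomial phase. Polynomial phases are isolated modulo constants, while $b\circ u^t$ moves by infinitesimal steps as $t$ grows. So it cannot move at all, except by constants.

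Two difficulties remain. The constants have to be excluded, and the pieces $c\chi$ of a general function may vanish on a large set. Both are resolved by showing that a character is polynomial, modulo functions of lower order, on degenerate cubes as well.

\subsection{Characters on degenerate cubes}

In this subsection $V$ is divisible and $\chi$ is a character of order $k$ on $V$. For non-zero $L\in\Z^n$, define $\chi_L(v):=\chi(L\cdot v)$ on $V^n$, and set $\chi_0:=1$. For $L,L_1,\dots,L_{k+1}\in\Z^n$, put
\[
D(L;L_1,\dots,L_{k+1}):=\prod_{\omega\in\{0,1\}^{k+1}}\mcc^{|\omega|}\chi_{L+\sum_i\omega_iL_i}.
\]
One instance of this is the function
\[
\Theta_\chi(v):=\prod_{\omega\ne0}\mcc^{|\omega|}\chi(\omega\cdot v)\qquad\text{on }V^{k+1}.
\]

\begin{lemma}\label{lem:polynomial}
Every function $D(L;L_1,\dots,L_{k+1})$ is of order $k-1$. In particular, so is $\Theta_\chi$.
\end{lemma}

\begin{proof}
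If $L,L_1,\dots,L_{k+1}$ are linearly independent, then $D$ is a pullback of $\Delta^{k+1}\chi$, and \eqref{eq:pullback} applies. In general we use the tricube device of \cite{ACS}. Add $k+1$ new variables, with coordinate forms $N_1,\dots,N_{k+1}$. By \eqref{eq:pullback}, this does not affect the conclusion. We have
\begin{equation}\label{eq:tricube}
D(L;L_1,\dots,L_{k+1})=\prod_{\omega}\mcc^{|\omega|}D\Big(L+\sum_i\omega_iL_i\,;\,N_1-\omega_1L_1,\dots,N_{k+1}-\omega_{k+1}L_{k+1}\Big).
\end{equation}
Indeed, this is the product over $i$ of the identities $\delta_0-\delta_{L_i}=(\delta_0-\delta_{N_i})-(\delta_{L_i}-\delta_{N_i})$ in the group ring of $\Z^{n+k+1}$. A factor on the right with non-zero base point has linearly independent arguments, so it is of order $k-1$. A factor with base point zero is a pullback of $\Theta:=\Theta_\chi$ along a surjective homomorphism. It therefore suffices to treat $\Theta$.

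Apply \eqref{eq:tricube} with $L=0$ and with the coordinate forms of $V^{k+1}$ as the $L_i$. Only the factor $\omega=0$ has base point zero, so $\Theta\otimes\overline\Theta$ is of order $k-1$ on $V^{2k+2}$. Let $\Theta':=\Theta-\E(\Theta\mid\mcz_{k-1})$. Then $\|\Theta'\otimes\overline\Theta\|_{U^k}=\|\Theta'\|_{U^k}\|\Theta\|_{U^k}=0$, and hence
\[
0=\langle\Theta'\otimes\overline\Theta,\Theta\otimes\overline\Theta\rangle=\|\Theta'\|_2^2 .\qedhere
\]
\end{proof}

We now use interpolation along lines to remove the zero set of an invariant piece.

\begin{lemma}\label{lem:support}
Let $c$ be of order $k-1$, and suppose that $g=c\chi$ is non-zero and $u$-invariant. Then
\[
g(x)=c'(x,y)\chi'(x,y)\quad\text{almost everywhere on }V^2,
\]
where $c'$ is of order $k-1$, $\chi'$ is a character of order $k$, and both are invariant under $u\times u$.
\end{lemma}

\begin{proof}
The set $A:=\{g\ne0\}$ has positive measure, is $u$-invariant, and belongs to $\mcz_{k-1}(V)$. After multiplying $\chi$ by $c/|c|$ on $A$, we may assume that $g=|g|\chi$. Then $\chi\circ u=\chi$ on $A$.

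Let $w(m):=\big(\binom m0,\dots,\binom mk\big)\in\Z^{k+1}$. Call a finitely supported integer sequence $(n_m)_{m\ge1}$ a \emph{rule} if $\sum_mn_mw(m)=w(0)$. By Lemma \ref{lem:polynomial}, the map $m\mapsto\chi_{(1,m)}$ is a polynomial of degree at most $k$ with values in the abelian group of functions of modulus one on $V^2$, taken modulo those of order $k-1$. By Newton's interpolation formula, every rule therefore satisfies
\begin{equation}\label{eq:rule}
\overline{\chi(x)}\prod_m\chi(x+my)^{n_m}\quad\text{is of order }k-1 .
\end{equation}

We claim that for almost every $(x,y)$, some rule is supported on
\[
N(x,y):=\{m\ge1:x+my\in A\}.
\]
The points $x+my$ are pairwise independent, as $V$ is divisible. By Chebyshev's inequality, $N(x,y)$ almost surely contains a multiple of every positive integer. In particular it is infinite, so the vectors $w(m)$, $m\in N(x,y)$, generate a subgroup of some finite index $q$ in $\Z^{k+1}$. If $m\in N(x,y)$ is a multiple of $q\cdot k!$, then $w(m)\equiv w(0)$ modulo $q$. So this subgroup contains $w(0)$, which proves the claim.

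Enumerate the rules, and set $\chi'(x,y):=\prod_m\chi(x+my)^{n_m}$, where $(n_m)$ is the first rule supported on $N(x,y)$. The set on which a given rule is chosen belongs to $\mcz_{k-1}(V^2)$ and is invariant under $u\times u$. Since only values of $\chi$ on $A$ are used, $\chi'$ is invariant. By \eqref{eq:rule}, $\chi(x)\overline{\chi'(x,y)}$ is of order $k-1$. Hence $\chi'$ is a character of order $k$, and $c'(x,y):=g(x)\overline{\chi'(x,y)}$ is invariant and of order $k-1$.
\end{proof}

\subsection{Proof of local rigidity}

We include the proof of the following well-known separation property of polynomial phases.

\begin{lemma}\label{lem:gap}
Let $k\ge0$, and let $\beta$ be a measurable function of modulus one on $V$ with $\Delta^{k+1}\beta=1$ almost everywhere. If $\|\beta-1\|_2<2^{-k}$, then $\beta$ is constant.
\end{lemma}

\begin{proof}
The case $k=0$ is clear. Let $k\ge1$ and $\beta_v(x):=\beta(x+v)\overline{\beta(x)}$, so that $\|\beta_v-1\|_2<2^{1-k}\le1$ for all $v$. By induction and Fubini's theorem, $\beta_v$ is constant for almost every $v$. The set of such $v$ is a subgroup of full measure, so it is all of $V$. The constants define a homomorphism from $V$ to the circle whose values are at distance less than $1$ from $1$. It is therefore trivial, and $\beta$ is constant.
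\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
We use induction on $k$, simultaneously for all $V$ and $u$. The case $k=0$ is trivial, so let $k\ge1$.

First let $b=\chi$ be a character of order $k$. The functions $\Delta^{k+1}\chi$ and $\Theta_\chi$ are of order $k-1$, by definition and by Lemma \ref{lem:polynomial}. They are invariant under the diagonal action of $u$, and hence under that of $u^t$ by the induction hypothesis. Thus $\beta_t:=(\chi\circ u^t)\overline\chi$ satisfies
\[
\Delta^{k+1}\beta_t=1\qquad\text{and}\qquad\prod_{\omega\ne0}\mcc^{|\omega|}\beta_t(\omega\cdot v)=1
\]
almost everywhere. If $\|\beta_t-1\|_2<2^{-k}$, then $\beta_t$ is constant by Lemma \ref{lem:gap}. The second identity forces this constant to be $1$, because $\sum_{\omega\ne0}(-1)^{|\omega|}=-1$. So for every internal $t$,
\begin{equation}\label{eq:dichotomy}
\|\chi\circ u^t-\chi\|_2=0\qquad\text{or}\qquad\|\chi\circ u^t-\chi\|_2\ge2^{-k}.
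\end{equation}
Write $\chi=\lim_j\chi_j$ and $d_j(n):=\|\chi_j\circ u_j^n-\chi_j\|_2$. Then $d_j(0)=0$ and $|d_j(n+1)-d_j(n)|\le d_j(1)$, where $\lim_jd_j(1)=0$. If the second alternative held for some $t$, we could find $t_j'$ between $0$ and $t_j$ with $\lim_jd_j(t_j')=2^{-k-1}$. This contradicts \eqref{eq:dichotomy}, so $\chi\circ u^t=\chi$.

Next let $b=c\chi$ with $c$ of order $k-1$, and assume that $b\neq0$. Write $b=c'\chi'$ on $V^2$ as in Lemma \ref{lem:support}. All internal powers of $u\times u$ fix $c'$ by the induction hypothesis, and they fix $\chi'$ by the previous case. Hence $b\circ u^t=b$.

In general, by Lemma \ref{lem:decomposition} we may assume that $b$ is a finite sum of functions $c\chi$, all invariant under $u^r$ for some $r\in\N$. The previous case, applied to $u^r$, shows that $b$ is invariant under $u^{rt'}$ for every internal $t'$. Every internal integer has the form $rt'+i$ with $0\le i<r$, and $b\circ u=b$. This completes the induction.
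\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Suppose that $(V_j,b_j,u_j,t_j)$ is a counterexample for $\delta=1/j$. The ultraproduct $V$ is divisible, and $b:=\lim_jb_j$ is $u$-invariant. It is orthogonal to every bounded function of zero $U^{k+1}$-norm, so it is of order $k$. Since $\|b\circ u^t-b\|_2\ge\epsilon$, this contradicts Theorem \ref{thm:rigidity}.
\end{proof}

\section{The correspondence principle}\label{sec:corr}

Let $W:=\F^d\times\F$, which is a divisible hyperfinite group. A \emph{word} is a function on $W$ of the form
\[
\Phi(x,h)=\prod_{m\in P}f_m(x+hm),
\]
where $P\subseteq\Z^d$ is finite and the $f_m$ are bounded and measurable on $\F^d$. Products of words are words. For $a\in\Z^d$, let $u_a(x,h):=(x+ha,h)$. This is an internal automorphism of $W$ which maps words to words.

\subsection{Ergodicity}

For internal subgroups $H_1,\dots,H_n$ of $W$, the box norm is defined by
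\[
\|f\|_{\Box(H_1,\dots,H_n)}^{2^n}:=\int_{W\times H_1\times\dots\times H_n}\Delta^nf .
\]
It is the $U^n$-norm if every $H_i$ equals $W$. If each $g_i$ is $1$-bounded and $H_i$-invariant, then $n$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:box}
\Big|\int f\prod_ig_i\Big|\le\|f\|_{\Box(H_1,\dots,H_n)} .
\end{equation}
We use the Bessel inequality for box norms of Tao and Ziegler \cite[Section 1.5]{TZ16}, in the case of subgroups. Its proof does not involve any inverse theorem.

\begin{theorem}\label{thm:bessel}
For $n\ge1$ and $\eta>0$ there exists $\eta'>0$ with the following property. Let $f$ be a $1$-bounded function on a finite abelian group, and let $H_{i,l}$ be subgroups, where $i$ ranges over a finite set $I$ and $l\in[n]$. Then
\[
\E_{i\in I}\|f\|_{\Box(H_{i,l}\,:\,l\in[n])}\ge\eta
\quad\Longrightarrow\quad
\E_{i,i'\in I}\|f\|_{\Box(H_{i,l}+H_{i',l'}\,:\,l,l'\in[n])}\ge\eta' .
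\]
\end{theorem}

As $\eta'$ does not depend on the group, the theorem passes to internal subgroups of $W$.

\begin{proposition}\label{prop:ergodic}
For every word $\Phi$ and every $q\in\N$,
\[
\E_{a\in[M]^d}\Phi(x+qha,h)\longrightarrow\int_{\F^d}\Phi(y,h)\dd y\qquad\text{in }L^2(W)\text{ as }M\to\infty .
\]
\end{proposition}

\begin{proof}
We may assume that $P\neq\emptyset$ and that the $f_m$ are $1$-bounded. By the mean ergodic theorem, the averages converge to the projection $b$ of $\Phi$ onto the functions invariant under all $u_{qa}$.

We first show that $b$ is of finite order. Choose $r$ with $2^r\ge d+1$, and let
\[
K:=|P|^{2^r},\qquad b':=b-\E(b\mid\mcz_{K-1}(W)).
\]
Then $|b'|\le2$ and $\|b'\|_{U^K}=0$. By \eqref{eq:pullback}, $b'$ is invariant under all $u_{qa}$. Hence
\[
\|b'\|_2^2=\langle b',b\rangle=\langle b',\Phi\circ u_{qa}\rangle\qquad\text{for every }a\in\Z^d .
\]
For $m\in\Z^d$, the function $f(x+hm)$ is invariant under the line $\ell_m:=\F\cdot(-m,1)$, whatever $f$ is. So \eqref{eq:box} gives
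\[
\|b'\|_{\Box(\ell_{m+qa}\,:\,m\in P)}\ge\|b'\|_2^2\qquad\text{for every }a\in\Z^d.
\]
Suppose that $b'\ne0$. Applying Theorem \ref{thm:bessel} to $b'/2$ a total of $r$ times, we find $\eta>0$, independent of $M$, such that
\[
\E_{a_1,\dots,a_{2^r}\in[M]^d}\|b'\|_{\Box\left(\sum_i\ell_{m_i+qa_i}\,:\,(m_i)\in P^{2^r}\right)}\ge\eta .
\]
For each $(m_i)$, the determinant of the vectors $(-m_i-qa_i,1)$, $i\le d+1$, is a non-zero integer polynomial in the $a_i$. So for all but a proportion $O(1/M)$ of the tuples $(a_i)$, none of these determinants vanishes. Since $\F$ has characteristic zero, all $K$ subgroups then equal $W$, and the box norm is $\|b'\|_{U^K}=0$. Letting $M\to\infty$ gives a contradiction. Thus $b$ is of order $K-1$.

Now apply Theorem \ref{thm:rigidity} to $u_{qe_i}$, where $e_1,\dots,e_d$ is the standard basis. Its $t$-th power is $(x,h)\mapsto(x+qthe_i,h)$, and $qt$ runs through all of $\F$ as $t$ runs through the internal integers. Hence $b$ is invariant under $(x,h)\mapsto(x+hy,h)$ for every $y\in\F^d$. Integrating over $y$ and using that $h\ne0$ almost surely, we obtain
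\[
b(x,h)=\int b(y,h)\dd y=\int\Phi(y,h)\dd y\quad\text{almost everywhere}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}(i)]
Consider the countably many words whose factors $f_m$ are products of members of $\mcf$ and their conjugates. For every $h$, the functions $\Phi(\cdot,h)$ span a $*$-algebra which generates $\mcx_h$. By Proposition \ref{prop:ergodic}, for each such word and each $q$ there is a subsequence of the ergodic averages of $\Phi(\cdot,h)$ over $q\Z^d$ which converges to a constant in $L^2(\F^d)$, for almost every $h$. Hence, for almost every $h$, each group $q\Z^d$ acts ergodically on $X_h$. Every finite index subgroup contains one of these groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Otherwise there are counterexamples with $p_j\ge j$ and $M_j\ge j$. Their limit defines a word $\Phi$. By Proposition \ref{prop:ergodic}, there is a fixed $M$ for which the limit along $j$ of the left-hand side is at most $\epsilon/4$. Up to a uniform error $O(M/M_j)$, an average over $[M_j]^d$ is a convex combination of averages over translates of $[M]^d$. These all have the same error in $L^2$. By the triangle inequality, the left-hand side for $M_j$ also has limit at most $\epsilon/4$, a contradiction.
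\end{proof}

\subsection{Cubes}

For $L_1,\dots,L_n\in\Z^r$ and $\phi_1,\dots,\phi_n\in L^\infty(\F^d)$, consider the identity
\begin{equation}\label{eq:match}
\begin{aligned}
\lim_{M_r\to\infty}\E_{a_r\in[M_r]^d}\cdots\lim_{M_1\to\infty}\E_{a_1\in[M_1]^d}&\int\prod_i\phi_i\Big(x+h\sum_lL_{i,l}a_l\Big)\dd x\\
=&\int\prod_i\phi_i\Big(x+\sum_lL_{i,l}v_l\Big)\dd(x,v),
\end{aligned}
\end{equation}
which includes the assertion that the limits exist. We say that $(L_i)$ is \emph{matched} if, for all words $\Phi_i$, this holds with $\phi_i=\Phi_i(\cdot,h)$ for almost every $h$. In that case, for almost every $h$ it holds for all $\phi_i\in L^\infty(\mcx_h)$. Indeed, the integrals are multilinear, and they are continuous under bounded $L^2$-approximation, uniformly in the $a_l$. So it is enough to check the countably many words used above.

\begin{lemma}\label{lem:oneparameter}
Let $S\subseteq\Z$. If every tuple with $r=1$ and entries in $S$ is matched, then so is every tuple with entries in $S^r$, for every $r$.
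\end{lemma}

\begin{proof}
We use induction on $r$. For fixed $a_2,\dots,a_r$, the functions $\Phi_i(x+h\sum_{l\ge2}L_{i,l}a_l,h)$ are words. So for almost every $h$ and all $a_2,\dots,a_r$, the innermost limit in \eqref{eq:match} equals
\[
\int\!\!\int\prod_i\Phi_i\Big(x+L_{i,1}v_1+h\sum_{l\ge2}L_{i,l}a_l,\,h\Big)\dd x\dd v_1 .
\]
For fixed $v_1$, the functions $\Phi_i(x+L_{i,1}v_1,h)$ are again words. By the induction hypothesis, \eqref{eq:match} holds for them and the remaining $r-1$ parameters, for almost every $h$. The set of $(h,v_1)$ for which it holds is Loeb measurable, since it is defined from limits of internal functions by integration and countably many limits. By Fubini's theorem, for almost every $h$ it holds for almost every $v_1$. Dominated convergence now allows us to take the integral over $v_1$ outside the remaining limits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}(ii)]
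For $r=1$ and $S=\{0,1\}$, the identity \eqref{eq:match} reads
\[
\lim_{M\to\infty}\E_{a\in[M]^d}\int\phi(x)\phi'(x+ha)\dd x=\int\phi\int\phi' .
\]
It holds by part (i), applied to the factors of the words in question. By Lemma \ref{lem:oneparameter}, the tuple $(\omega)_{\omega\in\{0,1\}^k}$ is matched. For this tuple, the left-hand side of \eqref{eq:match} is $\int\bigotimes\phi_\omega\dd\mu_h^{[k]}$, by $k$ applications of the mean ergodic theorem.
\end{proof}

\section{Recovering the inverse theorem}\label{sec:inverse}

From now on $d=1$. We show that every nilsystem factor of $X_h$ is a limit of periodic polynomial orbits. Theorem \ref{thm:D} then follows by applying the Host--Kra theorem to $X_h$.

\subsection{Lifting maps that preserve cubes}

Let $Y=G/\Gamma$ be a filtered nilmanifold of degree $s$. Thus $G$ is connected and simply connected, and $G=G^{(0)}=G^{(1)}\ge G^{(2)}\ge\cdots$ is a filtration by connected rational subgroups with $G^{(s+1)}$ trivial. The polynomial sequences $\Poly(\Z,G_\bullet)$ form a group. They are the sequences $\prod_{i=0}^sg_i^{\binom ni}$ with $g_i\in G^{(i)}$; see \cite[Appendix A]{VdE}. The torus $K:=G^{(s)}/(G^{(s)}\cap\Gamma)$, written additively, acts freely on $Y$. The quotient $Y'=G/G^{(s)}\Gamma$ is a filtered nilmanifold of degree $s-1$.

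Let $C^n(Y)\subseteq Y^{\{0,1\}^n}$ be the closed set of Host--Kra cubes of $Y$. We use the following standard facts; see \cite[Appendix E]{GT} and \cite{HK18}.
\begin{enumerate}[(a)]
\item If $g\in\Poly(\Z,G_\bullet)$, then $(g(x+\omega\cdot v)\Gamma)_\omega\in C^n(Y)$ for all $x\in\Z$ and $v\in\Z^n$.
\item Faces of cubes are cubes, and cubes of $Y$ project to cubes of $Y'$.
\item If $(y_\omega)$ and $(\kappa_\omega\cdot y_\omega)$ lie in $C^{s+1}(Y)$, where $\kappa_\omega\in K$, then $\sum_\omega(-1)^{|\omega|}\kappa_\omega=0$.
\end{enumerate}
We also use the theorem of Eisner and Tao \cite[Theorem 1.1]{ET}: a $1$-bounded function on a finite abelian group with $U^{s+1}$-norm $1-o(1)$ is within $o(1)$ in $L^1$ of a polynomial phase of degree at most $s$, uniformly in the group.

A map $\pi\colon\F\to Y$ is a \emph{polynomial limit} if there are $g_j\in\Poly(\Z,G_\bullet)$ such that $g_j(n)\Gamma$ is $p_j$-periodic and $\pi(x)=\lim_jg_j(x_j)\Gamma$ almost everywhere. The next lemma is a special case of the stability theorem in \cite{CS2}, and periodic lifts were studied in \cite{CSi}. We give a short direct proof.

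\begin{lemma}\label{lem:lifting}
Let $\pi\colon\F\to Y$ be measurable, with $(\pi(x+\omega\cdot v))_\omega\in C^{s+1}(Y)$ for almost every $(x,v)$. Then $\pi$ is a polynomial limit.
\end{lemma}

\begin{proof}
We use induction on $s$, the case $s=0$ being trivial. By (b) and the induction hypothesis, the projection of $\pi$ to $Y'$ is a polynomial limit. Lifting Taylor coefficients, we obtain $g_j\in\Poly(\Z,G_\bullet)$ which define this limit and are $p_j$-periodic modulo $G^{(s)}\Gamma$.

We first make these orbits periodic in $Y$. Drop the index $j$, and let $r(n):=g(n)^{-1}g(n+p)$, which lies in $G^{(s)}\Gamma$. Since $G^{(s)}$ is central, $z\gamma\mapsto z$ defines a homomorphism $G^{(s)}\Gamma\to K$. Let $\theta(n)$ be the image of $r(n)$, so that
\[
g(n+p)\Gamma=\theta(n)\cdot g(n)\Gamma .
\]
The sequence $r^{-1}$ is a discrete derivative of the polynomial sequence $g^{-1}$, so any $s$ further derivatives of it are trivial. Hence $\theta\colon\Z\to K$ is a polynomial of degree at most $s-1$. As $G^{(s)}$ is a real vector space, there is a polynomial $q\colon\Z\to G^{(s)}$ of degree at most $s$ such that $q(n+p)-q(n)$ projects to $-\theta(n)$. After replacing $g$ by the polynomial sequence $qg$, the orbit $g(n)\Gamma$ is $p$-periodic.

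Let $\pi_0(x):=\lim_jg_j(x_j)\Gamma$. It has the same projection to $Y'$ as $\pi$, so $\pi=\kappa\cdot\pi_0$ almost everywhere for a measurable map $\kappa\colon\F\to K$. By (a), $\pi_0$ sends cubes to cubes. By (c), the alternating sum of $\kappa$ over almost every $(s+1)$-dimensional cube vanishes. Applying the theorem of Eisner and Tao to each coordinate of $K$, we see that $\kappa$ is almost everywhere a limit of polynomials $\Z/p_j\Z\to K$ of degree at most $s$. Lift these to polynomials $\Z\to G^{(s)}$ of degree at most $s$, and multiply $g_j$ by the lifts.
\end{proof}

\subsection{Nilsystem factors of the sampled system}

\begin{proposition}\label{prop:factor}
Let $h$ satisfy parts (i) and (ii) of Theorem \ref{thm:A}, and let $\pi$ be a factor map from $X_h$ to an $s$-step nilsystem $(Y,T)$. Then $Y$ carries the structure of a filtered nilmanifold of degree $s$ for which $\pi$ is a polynomial limit.
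\end{proposition}

\begin{proof}
The nilsystem is totally ergodic, so $Y$ is connected. Write $Y=G/\Gamma$ in reduced form, so that $G=\langle G^o,\tau\rangle$, where $T$ is the translation by $\tau$. The terms $G_i$, $i\ge2$, of the lower central series are then connected and rational; see \cite[Chapter 10]{HK18}. As $Y$ is connected, $G=G^o\Gamma$. Hence $Y=G^o/(\Gamma\cap G^o)$, and we equip it with the filtration $G^o\ge G^o\ge G_2\ge\cdots\ge G_s$. Passing to the universal cover of $G^o$ gives a filtered nilmanifold, and polynomial sequences lift to the cover through their Taylor coefficients.

Choose $\gamma\in\Gamma$ with $\tau\gamma^{-1}\in G^o$. For $y\in G^o$, the sequence $\tau^ny\gamma^{-n}$ is polynomial for the lower central series of $G$, and it takes values in $G^o$. So it is polynomial for our filtration, and it projects to the orbit of $y\Gamma$. By (a), every configuration $(T^{\omega\cdot n}y\Gamma)_\omega$ is a cube. The measure $\mu_Y^{[s+1]}$ is an iterated limit of measures carried by such configurations, so it is supported on $C^{s+1}(Y)$.

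We regard $\pi$ as an $\mcx_h$-measurable map on $\F$. By Theorem \ref{thm:A}(ii), the law of $(\pi(x+\omega\cdot v))_\omega$ is $\mu_Y^{[s+1]}$. Hence Lemma \ref{lem:lifting} applies.
\end{proof}

\subsection{Proof of the inverse theorem}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Suppose that the theorem fails. Then for each $j$ there are a prime $p_j\ge j$, a $1$-bounded function $f_j$ with $\|f_j\|_{U^{s+1}}\ge\delta$, and a set $B_j$ of more than $\delta p_j$ values of $h$ for which the conclusion is false with $M=j$. Let $f:=\lim_jf_j$ and $\mcf:=\{f\}$. The ultraproduct of the $B_j$ has positive measure, so it contains an element $h=(h_j)$ satisfying parts (i) and (ii) of Theorem \ref{thm:A}.

The system $X_h$ is ergodic, and $\|f\|_{U^{s+1}(X_h)}=\|f\|_{U^{s+1}}\ge\delta$. By the Host--Kra structure theorem, there are a factor map $\pi$ onto an $s$-step nilsystem $Y$ and a smooth function $\Psi$ on $Y$ such that
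\[
c:=\Big|\int f\cdot\overline{\Psi\circ\pi}\Big|>0 .
\]
By Proposition \ref{prop:factor}, $\Psi\circ\pi=\lim_j\psi_j$ for $p_j$-periodic nilsequences $\psi_j(n)=\Psi(g_j(n)\Gamma)$ of degree $s$. Choose an integer $R>1/c$ which bounds the complexity of $Y$ and the Lipschitz norm of $\Psi$. Since $\Psi\circ\pi$ is $\mcx_h$-measurable, there is a polynomial $Q$ in finitely many of the functions $f(x+mh)$ and their conjugates with $\|\Psi\circ\pi-Q\|_2^2<\epsilon(R)$.

Neither $R$ nor $Q$ depends on $j$. So for all $j$ in a set belonging to the ultrafilter, the conclusion holds for $f_j$ and $h_j$ with $M=j$. This contradicts $h_j\in B_j$.
\end{proof}

The inverse theorem on intervals, as stated in \cite{GTZ}, follows in the usual way. A function on $[N]$ is extended by zero to $\Z/p\Z$, where $p$ is a prime between $2^{s+1}N$ and $2^{s+2}N$, and bounded $N$ is handled by Fourier expansion. The only step in the whole argument that produces a nilmanifold is the application of the Host--Kra theorem to $X_h$. Together with \cite{Tao,VJ,VdE}, this shows that each of the two theorems can be deduced from the other.

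\section{Linear configurations}\label{sec:linear}

We need the description of the limit of multiple averages on a nilsystem. Let $(Y=G/\Gamma,T)$ be an ergodic nilsystem of step at most $k$, in reduced form. Let $HP_k(Y)\subseteq Y^{k+1}$ be the subnilmanifold of all tuples $(g(0)\Gamma,\dots,g(k)\Gamma)$, where $g$ is polynomial for the lower central series of $G$. By \cite[Section 5]{BHK}, it carries exactly one probability measure invariant under both
\begin{equation}\label{eq:two}
T\times T\times\dots\times T\qquad\text{and}\qquad\mathrm{Id}\times T\times\dots\times T^k .
\end{equation}
In particular, this measure is the limit of the laws of $(y,T^ny,\dots,T^{kn}y)$, averaged over $n\in[M]$, since every limit point of these laws is such a measure.

\begin{proof}[Proof of Theorem \ref{thm:A}(iii)]
By Lemma \ref{lem:oneparameter} with $S=\Z$, it suffices to treat $r=1$. After translating $x$ and inserting constant functions, we may assume that the coefficients are $0,1,\dots,k$ with $k\ge2$. So let $\mcf$ be any countable family, and let $h$ satisfy (i) and (ii). We have to show that
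\begin{equation}\label{eq:AP}
\lim_{M\to\infty}\E_{a\in[M]}\int\prod_{i=0}^k\phi_i(x+iah)\dd x=\int\prod_{i=0}^k\phi_i(x+iv)\dd(x,v)
\end{equation}
for all $\phi_i\in L^\infty(\mcx_h)$.

The left-hand side exists and is unchanged if each $\phi_i$ is replaced by its conditional expectation onto $Z_{k-1}(X_h)$; see \cite{HK05}. The right-hand side is unchanged as well, because it is controlled by the Gowers $U^k$-norm of each $\phi_i$, and this is the $U^k(X_h)$-seminorm by (ii). By the Host--Kra theorem and approximation, we may assume that each $\phi_i$ is a continuous function of a single factor map $\pi$ onto a $(k-1)$-step nilsystem $Y$.

Let $\nu$ be the law of $(\pi(x+iv))_{i=0}^k$. By Proposition \ref{prop:factor} and its proof, $\pi$ is a limit of orbits which are polynomial for the lower central series. Hence $\nu$ is supported on $HP_k(Y)$. Since $\pi(x+h)=T\pi(x)$ almost everywhere, the substitutions $x\mapsto x+h$ and $v\mapsto v+h$ show that $\nu$ is invariant under both maps in \eqref{eq:two}. By uniqueness, $\nu$ is the measure that gives the left-hand side of \eqref{eq:AP}.
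\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
If the theorem fails, we obtain in the limit internal sets $A\subseteq\F$ and $A'\subseteq\F'$ with $t(S,A)=t(S,A')$ for all finite $S\subseteq\Z$, but $t(\Sigma,A)\ne t(\Sigma,A')$.

Let $P_h$ be the law of the sequence $(\mathbf 1_A(x+nh))_{n\in\Z}$ in $\{0,1\}^\Z$, and define $P'_h$ in the same way from $A'$. By inclusion and exclusion, the numbers $t(S,A)$ determine $\int P_h\dd h$. Hence $\int P_h\dd h=\int P_h'\dd h$. By Theorem \ref{thm:A}(i), almost all of the measures $P_h$ and $P'_h$ are ergodic. By uniqueness of the ergodic decomposition, $P_h$ and $P_h'$ have the same distribution.

The left-hand side of Theorem \ref{thm:A}(iii), for the forms in $\Sigma$ and $\phi_i=\mathbf 1_A$, is a Borel function of $P_h$. It equals $t(\Sigma,A)$ almost surely, and the same function of $P_h'$ equals $t(\Sigma,A')$ almost surely. Therefore $t(\Sigma,A)=t(\Sigma,A')$, a contradiction.
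\end{proof}

\end{document}
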